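# The exact growth of translation-invariant random entire functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer B. Weiss's question on the minimal growth of measurable entire functions, in any number of variables. Let $\Phi$ be non-decreasing. If $\int^\infty t\,dt/\Phi(t)=\infty$, then every translation-invariant probability measure on entire functions with $\log\log M_F(R)\le\Phi(\log R)$ for large $R$ is carried by the constants. If the integral converges, then every free probability-preserving action of $\mathbb C^m$ is isomorphic to the translation action with such a measure. We also find the exact growth of stationary harmonic and subharmonic functions on $\mathbb R^d$, their exact tails, and the exact growth of stationary entire functions with prescribed zeros.

## 1. Introduction

A *system* is a Borel action $T$ of $\mathbb R^d$, or of $\mathbb C^m=\mathbb R^{2m}$, preserving a probability measure $\mathbb P$ on a standard Borel space $X$. Ergodicity is not assumed. A *field* is a Borel function $f$ on $X$, viewed as the random function $f_x(z)=f(T_zx)$. A field is entire, harmonic, subharmonic or non-constant if almost every $f_x$ is. We often omit $x$.

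Entire fields are Weiss's *measurable entire functions*. Their laws are exactly the translation-invariant probability measures on entire functions. Write $M_F(R)=\max_{|z|\le R}|F(z)|$.

### Previous results

Weiss [W] proved that every free $\mathbb C$-system carries a non-constant entire field, and asked how slowly such a field can grow. The question has two forms [G1]: the system may be chosen, or it may be given.

* Buhovsky, Glücksam, Logunov and Sodin [BGLS] proved that $\log\log M_F(R)/\log^{2-\varepsilon}R\to\infty$ almost surely. They constructed an invariant measure with $\log\log M_F(R)=o(\log^{2+\varepsilon}R)$.
* Glücksam [G2], using ideas of Jones and Makarov [JM], improved the lower bound to $\liminf\log\log M_F(R)/\log^2R>0$. For subharmonic functions on $\mathbb R^d$ that oscillate in most unit cubes, she found the rate $\exp(c\log^{d/(d-1)}R)$. She noted that her extremal examples do not yield invariant measures by the method of [BGLS].
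* For a given free $\mathbb C$-system, the best upper bound was $\log\log M_F(R)\le\log^{3+\varepsilon}R$, due to Glücksam [G1].
* For free $\mathbb C^m$-systems, Glücksam and Weiss [GW] proved existence, and Duckworth and Slutsky [DS] made $x\mapsto F_x$ injective. These results have no growth bound.
* For tails, [BGLS] proved that $\mathbb E(\log^+\log^+|F(0)|)^{1+\varepsilon}=\infty$, and gave an example with $\mathbb P(\log\log|F(0)|>t)=O(1/t)$.
* Every aperiodic stationary point process in $\mathbb C$ is the zero set of an entire field. This is due to Sodin, Wennman and Yakir, and in Borel form to Slutsky, Sodin and Wennman [SSW1, SSW2]. It has no growth bound.

Ivrii and Kreitner [IK] recently found an integral test for the analogous problem in the hyperbolic disc. There the scale and the mechanism of growth are different.

### New results

Throughout, $\Phi:(0,\infty)\to(0,\infty)$ is non-decreasing. No other regularity is assumed. In almost sure statements, "large $R$" means $R\ge R_0(x)$.

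**Theorem 1.** Let $m\ge1$.

(a) Every non-constant entire field on $\mathbb C^m$ satisfies, almost surely,
$$\int^\infty\frac{\log R}{\log\log M_F(R)}\,\frac{dR}R<\infty .$$

(b) If $\int^\infty t\,dt/\Phi(t)<\infty$, then every free $\mathbb C^m$-system carries a non-constant entire field such that, almost surely,
$$\log\log M_F(R)\le\Phi(\log R)\quad\text{for large }R .$$
Moreover, $x\mapsto F_x$ is injective on a set of full measure, and hence is an isomorphism of systems.

So both forms of Weiss's question have the same answer, and it does not depend on $m$. The rate $\log^2R\,(\log\log R)^{1+\varepsilon}$ is attained on every free system. The rate $O(\log^2R\,\log\log R)$ is attained on none. Part (a) also implies $\log\log M_F(R)/\log^2R\to\infty$.

The construction in [BGLS] uses corridors of summable widths, and already points to the convergence condition for one special $\mathbb C$-system. What is new in Theorem 1 is that the condition is necessary, and that it suffices for all free systems, in all dimensions, with injectivity.

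Define the *height* of a subharmonic field $u$ to be $v=\log^+u$. Define the height of a harmonic or entire field $f$ to be $v=\log^+\log^+|f|$. Put $v^*(R)=\max_{|z|\le R}v(z)$.

**Theorem 2.** Let $d\ge2$. The following hold for subharmonic fields on $\mathbb R^d$, and also for harmonic fields, each with its own height.

(a) Every non-constant field satisfies $\displaystyle\int^\infty\Big(\frac{\log R}{v^*(R)}\Big)^{d-1}\frac{dR}R<\infty$ almost surely.

(b) If $\int^\infty(t/\Phi(t))^{d-1}dt<\infty$, then every free system carries a non-constant field with $v^*(R)\le\Phi(\log R)$ for large $R$, almost surely.

**Theorem 3.** The following hold for subharmonic fields and for harmonic fields on $\mathbb R^d$, $d\ge2$. They also hold for entire fields on $\mathbb C$, with $d=2$.

(a) Every non-constant field satisfies $\displaystyle\int^\infty\big(\mathbb P(v(0)>t)/t\big)^{1/d}dt=\infty$.

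(b) Let $\psi$ be non-increasing, with $\psi(t)\ge t^{-A}$ for some $A$ and all large $t$. If $\int^\infty(\psi(t)/t)^{1/d}dt=\infty$, then every free system carries a non-constant field with $\mathbb P(v(0)>t)\le\psi(t)$ for large $t$.

For entire functions, the tail $1/(t\log^2t)$ is therefore possible and $1/(t\log^{2+\varepsilon}t)$ is not. In particular, $\mathbb E\log^+\log^+|F(0)|$ can be finite. Part (a) is close to Domar's boundedness theorems [D]; the main point is (b).

**Theorem 4.** (a) If the zeros of a non-constant entire field on $\mathbb C$, counted with multiplicity, have finite intensity, then almost surely
$$\int^\infty\frac{\log R}{\log\log\log M_F(R)}\,\frac{dR}R<\infty .$$

(b) Let $\sigma$ be a stationary point process in $\mathbb C$ of finite intensity that almost surely has no non-zero period, such as the Poisson process. If $\int^\infty t\,dt/\Phi(t)<\infty$, then there is an entire field $F$, a measurable function of $\sigma$, with zero divisor $\sigma$ and with $\log\log\log M_F(R)\le\Phi(\log R)$ for large $R$, almost surely.

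### Methods and notation

The lower bounds combine Domar's level-set argument with the maximal inequality and an averaging over scales. The constructions use nets at every dyadic scale in place of Rokhlin towers, together with quantitative pole shifting in the tradition of Runge and Keldysh. Summable corridors come from [BGLS], and cutting $\mathbb C^m$ by real hyperplanes comes from [GW]. Stationary solutions of $\Delta u=1$ are in the spirit of Tsirelson [T].

We write $B(c,r)$ for an open ball, $|A|$ for volume, and $\langle g\rangle_Q$ for the average of $g$ over $Q$. Constants $C$ depend only on the dimension unless stated otherwise.

## 2. Two lemmas on harmonic functions

Let $h$ be harmonic in $B(c,r)\subset\mathbb R^d$, possibly complex-valued. Write $h(c+w)=\sum h_k(w)$ with $h_k$ homogeneous and harmonic of degree $k$. The dimension of the space of spherical harmonics of degree $k$ grows polynomially in $k$. Orthogonality on spheres therefore gives
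$$|h_k(w)|\le C_0\,(2|w|/r)^k\sup_{B(c,r)}|h|\qquad(w\in\mathbb R^d).\tag{2.1}$$

The first lemma is a standard form of propagation of smallness.

**Lemma 5.** There are $\eta,a_0>0$, depending only on $d$, with the following property. Let $a\ge a_0$ and let $h$ be real and harmonic in $B=B(y,r)$. If $|h|\le e^{3a}$ and $|h(y)|\ge e^{3a/4}$, then $|B\cap\{|h|>e^{a/2}\}|\ge\eta|B|$.

*Proof.* Take $B=B(0,1)$. By (2.1), the Taylor polynomial $P$ of degree $N=\lceil5a\rceil$ satisfies $|h-P|\le C_0$ on $B(0,1/4)$. If the conclusion fails, then $\{|h|>e^{a/2}\}$ has relative length at most $\theta=4\eta^{1/d}$ on some radius of $B(0,1/4)$. The Remez inequality on that radius gives
$$|P(0)|\le\Big(\frac{1+\sqrt\theta}{1-\sqrt\theta}\Big)^N(e^{a/2}+C_0).$$
For small $\eta$ and large $a$, this contradicts $|h(0)|\ge e^{3a/4}$. ∎

Next, let $c_i\in\mathbb R^d$ and $r_i>0$, $i\ge0$, satisfy
$$|c_{i+1}-c_i|\le r_i,\qquad r_{i+1}\ge r_i/2 .\tag{2.2}$$
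Fix an integer $N\ge d+1$ with $2^N\ge2C_0$, and put $N_i=2^iN$. Let $\pi_ih$ be the Taylor polynomial of $h$ at $c_i$ of degree $N_i$. For $h$ harmonic near $c_i$, set
$$\nu_i(h)=(\pi_0\pi_1\cdots\pi_ih)(c_0).$$
This is a finite real linear combination of derivatives of $h$ at $c_i$. Clearly $\nu_0(h)=h(c_0)$ and $\nu_i(1)=1$.

**Lemma 6 (pole shifting).** For $h$ harmonic in the indicated ball,
$$|\nu_i(h)|\le2^{7N_i}\sup_{B(c_i,r_i)}|h|,\tag{2.3}$$
$$|\nu_{i+1}(h)-\nu_i(h)|\le(64r_i/\rho)^{N_{i+1}}\sup_{B(c_{i+1},\rho)}|h|\qquad(\rho\ge8r_i).\tag{2.4}$$

*Proof.* We have $B(c_i,r_i)\subset B(c_{i+1},2r_i)$. On this ball, (2.1) gives
$$|\pi_{i+1}h|\le2C_08^{N_{i+1}}\sup_{B(c_{i+1},r_{i+1})}|h|,$$
$$|h-\pi_{i+1}h|\le C_0(4r_i/\rho)^{N_{i+1}}\sup_{B(c_{i+1},\rho)}|h| .$$
Since $\nu_{i+1}=\nu_i\circ\pi_{i+1}$ and $2^{7N_i}\cdot2C_08^{N_{i+1}}\le2^{7N_{i+1}}$, the first bound proves (2.3) by induction. Applying (2.3) to $h-\pi_{i+1}h$ gives (2.4), because $C_02^{7N_i}\le16^{N_{i+1}}$. ∎

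## 3. The lower bounds

Let $v\ge0$ be a field on $\mathbb R^d$, $d\ge2$, that is almost surely finite, upper semicontinuous and unbounded. For integers $j\ge0$ put
$$R_j(z)=\operatorname{dist}(z,\{v\ge j\}),\qquad\delta_j=1-R_j/R_{j+1},\qquad A_j=\{j-1\le v<j+1\}.$$
Here $\delta_j=0$ if $R_{j+1}=0$. Note that $R_0=0$ and $R_j\uparrow\infty$.

**Proposition 7.** Let $\eta=\eta(d)>0$. Suppose that, almost surely, the inequality
$$\eta\,\delta_j(z)^d\,|B(z,R_{j+1}(z))|\le|A_j\cap B(z,R_{j+1}(z))|\tag{3.1}$$
holds at $z=0$ for all large $j$. Then $v$ satisfies the conclusions of Theorems 2(a) and 3(a).

*Proof.* Let $\mathcal MA(z)=\sup_r|A\cap B(z,r)|/|B(z,r)|$. We use the Hardy–Littlewood inequality $|\{\mathcal MA>t\}|\le C|A|/t$. For a stationary random set we use Wiener's inequality $\mathbb P(\mathcal MA(0)>t)\le C\,\mathbb P(0\in A)/t$. Since $1/d<1$, integration in $t$ gives, respectively,
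$$\langle(\mathcal MA)^{1/d}\rangle_Q\le C(|A|/|Q|)^{1/d},\qquad\mathbb E\big[\mathcal MA(0)^{1/d}\big]\le C\,\mathbb P(0\in A)^{1/d}.\tag{3.2}$$

*Step 1: tails.* Put $p_j=\mathbb P(0\in A_j)$, so that $\sum p_j\le2$. Since $R_j(0)\to\infty$, we have $\sum\delta_j(0)=\infty$. By (3.1) and (3.2), $\sum p_j^{1/d}=\infty$. Hölder's inequality on the blocks $2^k<j\le2^{k+1}$ gives
$$\sum_k\big(2^{k(d-1)}\,\mathbb P(v(0)\ge2^k)\big)^{1/d}=\infty .$$
This is equivalent to the conclusion of Theorem 3(a).

*Step 2: regular points.* By Wiener's inequality, $\sum_j\mathbb P(\mathcal MA_j(0)>\eta2^{-d})<\infty$. So, almost surely, $\delta_j(0)\le1/2$ for large $j$.

For a positive integer $K$, call $z$ *$K$-regular* if (3.1) holds for all $j\ge K$ and $R_{j+1}(z)\le2R_j(z)+K$ for all $j\ge0$. The probability that $0$ is not $K$-regular tends to $0$ as $K\to\infty$. Apply Wiener's inequality to the set of points that are not $K$-regular. It follows that, almost surely, there is a $K$ such that at least half the volume of every cube containing $0$ is $K$-regular.

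*Step 3: one cube.* Let $Q\ni0$ be a cube of side $L$, and put $H=1+\sup_Qv$. We claim that, for $L$ large in terms of $K$,
$$\frac{\log^dL}{H^{d-1}}\le C\Big\langle\Big(\frac{1+v}H\Big)^{1/2}\Big\rangle_Q.\tag{3.3}$$

The $K$-regular points of $Q$ at distance at least $L/(8d)$ from $\partial Q$ fill at least a quarter of $Q$. Fix such a point $z$. Let $J$ be the largest index with $R_J(z)<L/(8d)$. Then $J<H$.

The numbers $\rho_j=R_j(z)+K$ satisfy $\rho_0=K$, $\rho_{j+1}\le2\rho_j$ and $\rho_J\ge L/(16d)$. Also
$$\log\frac{\rho_{j+1}}{\rho_j}\le2\,\frac{\rho_{j+1}-\rho_j}{\rho_{j+1}}\le2\delta_j(z).$$
For $j<J$, the ball in (3.1) lies in $Q$. Summing over $j<J$ gives
$$\log\frac L{16dK}\le2K+C\sum_{1\le j\le H}\mathcal M(A_j\cap Q)(z)^{1/d}.$$

Put $q_j=|A_j\cap Q|/|Q|$. Averaging over $z$ and using (3.2), we get $\log L\le C\sum_{1\le j\le H}q_j^{1/d}$ for large $L$. By Hölder's inequality,
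$$\log^dL\le C\Big(\sum_{1\le j\le H}j^{-\frac1{2(d-1)}}\Big)^{d-1}\sum_jj^{1/2}q_j\le CH^{d-3/2}\big\langle(1+v)^{1/2}\big\rangle_Q .$$
This is (3.3).

*Step 4: summing over scales.* Let $L_k=2^{2^k}$. Independently of $v$, take nested grids of cubes of sides $L_k$, positioned by the Haar measure on $\varprojlim\mathbb R^d/L_k\mathbb Z^d$. Let $Q_k(z)$ be the cube of the $k$-th grid containing $z$. Put
$$H_k(z)=1+\sup_{Q_k(z)}v,\qquad g_k=\mathbf 1_{\{H_{k+1}\ge2H_k\}}\Big(\frac{1+v}{H_k}\Big)^{1/2}.$$
At each point, the non-zero terms $g_k$ are at most $1$ and decrease by a factor of at least $\sqrt2$. Hence $\sum_kg_k\le4$.

Stationarity gives
$$\mathbb E\big[g_k(y)\mathbf 1_{\{y\in Q_k(0)\}}\big]=\mathbb E\big[g_k(0)\mathbf 1_{\{-y\in Q_k(0)\}}\big].$$
Integrating in $y$, we get $\mathbb E\langle g_k\rangle_{Q_k(0)}=\mathbb Eg_k(0)$. Therefore $\sum_k\langle g_k\rangle_{Q_k(0)}<\infty$ almost surely.

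Let $a_k=2^{kd}/H_k(0)^{d-1}$. Both $H_k$ and $H_{k+1}$ are constant on $Q_k(0)$. So, by (3.3), the sequence $(a_k)$ is bounded, and it is summable over those $k$ with $H_{k+1}(0)\ge2H_k(0)$.

For every other $k$ we have $a_{k+1}\ge2a_k$. Each run of these other indices is therefore finite, and its sum is at most the term that follows it. Thus $\sum a_k<\infty$.

Finally, $1+v^*(R)\ge H_k(0)$ for $R\ge L_{k+1}$ and large $k$. So the interval $[L_{k+1},L_{k+2}]$ contributes at most $Ca_k$ to the integral in Theorem 2(a). ∎

**Proof of Theorems 1(a), 2(a) and 3(a).** First we check that $v$ is unbounded. For harmonic and entire fields this is Liouville's theorem.

For a subharmonic field $u$, suppose that an invariant event $\{\sup u\le K\}$ has positive probability, and condition on it. The bounded field $w=\max(u,-K')$ has the same expectation as its ball averages. So the sub-mean inequality is an equality almost everywhere, for all rational radii. Thus $w$ is harmonic and bounded, hence constant. Since $K'$ is arbitrary, $u$ is constant on that event, a contradiction.

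Now we check (3.1). Write $R_j=R_j(0)$, and assume $R_j<R_{j+1}$. Choose $y$ with $|y|=R_j$ and $v(y)\ge j$. The ball $B=B(y,R_{j+1}-R_j)$ lies in $B(0,R_{j+1})$, so $v<j+1$ on $B$. It suffices to show that $\theta=|B\cap\{v\ge j-1\}|/|B|$ is at least $\eta$.

In the subharmonic case, $e^j\le u(y)\le e^{j-1}+\theta e^{j+1}$, so $\theta\ge1/5$. In the harmonic case, apply Lemma 5 with $a=e^j$. For an entire field on $\mathbb C$, take $u=\log|F|$.

Finally, let $F$ be a non-constant entire field on $\mathbb C^m$. The zero set of $\nabla F$ has volume zero, so $\nabla F(0)\ne0$ almost surely, by stationarity. Hence the restriction of $F$ to some coordinate axis is non-constant. For each axis, condition on this event and apply the case $m=1$ to the action of that axis. ∎

**Proof of Theorem 4(a).** Let $w$ be the convolution of $\log|F|$ with a smooth radial probability density supported in the unit disc. Then $w\ge\log|F|$. We apply Proposition 7 to $v=\log^+\log^+|w|$.

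Finite intensity implies that $\sum_{F(\lambda)=0}(1+|\lambda|)^{-3}<\infty$ almost surely. So there are $O(R^3)$ zeros in $B(0,R+1)$. Subtracting their smoothed potentials, we find, for large $R$, a harmonic function $h$ on $B(0,R)$ with $|w-h|\le R^4$.

Take $R=R_{j+1}(0)$ and $a=e^j$. Then $\log\log M_F(R)\le ea$, so Theorem 1(a) gives $\log R=o(a)$. Thus $|w-h|\le e^{o(a)}$. Lemma 5, applied to $h$ on the ball $B$ of the previous proof, gives (3.1) for large $j$.

Almost surely $F(0)\neq0$. By the sub-mean inequality and Theorem 1(a), for large $R$,
$$\max_{|z|\le R}|w|\le C\int_{B(0,2R)}\big|\log|F|\big|\le CR^2\big(\log M_F(2R)+\big|\log|F(0)|\big|\big)\le\log^2M_F(2R).$$
Hence $v^*(R)\le\log\log\log M_F(2R)+\log2$, and Proposition 7 completes the proof. ∎

## 4. Nets

From now on the system is free. By Kechris's theorem [K] (see also [SSW2]), for each $r>0$ there is a Borel set meeting every orbit in a non-empty $r$-separated set. Run through its rational translates, each time adding the points at distance at least $r$ from all points chosen earlier. The result is Borel and $r$-separated, and every point is within distance $r$ of it.

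Taking $r=2^n$, we obtain $2^n$-separated, $2^n$-dense sets $\Gamma_n(x)\subset\mathbb R^d$, $n\ge1$, with $\Gamma_n(T_zx)=\Gamma_n(x)-z$.

The *$n$-cells* are the Voronoi cells of $\Gamma_n$, with ties broken lexicographically. The cell with centre $c$ contains $B(c,2^{n-1})$ and lies in $\overline B(c,2^n)$.

Suppose that a stationary set $Z$ is a union, over $c\in\Gamma_n$, of sets of volume at most $V$ lying within a bounded distance of $c$. Averaging over large balls gives
$$\mathbb P(0\in Z)\le CV2^{-nd}.\tag{4.1}$$

All constructions below are given by Borel formulas that commute with translations, so they define fields.

## 5. Proof of Theorem 1(b)

Here $d=2m$. A holomorphic polynomial $P$ has *size $D$ on $B(c,r)$* if
$$|P(z)|\le(e+|z-c|/r)^D\quad\text{for all }z\in\mathbb C^m.$$

### Gluing polynomials

**Lemma 8.** Let $0<\varepsilon\le1$ and $D\ge1$. There is a polynomial $\chi$ in one variable, of size $e^{C/\varepsilon}D$ on the unit disc, such that
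$$|\chi(\zeta)-\mathbf 1_{\{\operatorname{Re}\zeta>0\}}|\le e^{-D}\quad\text{on }S=\{|\zeta|\le1,\ |\operatorname{Re}\zeta|\ge\varepsilon\}.$$

*Proof.* Let $\gamma$ be the boundary of $\{|w|<2,\ \operatorname{Re}w>0\}$, and let $h_\zeta(w)=1/(w-\zeta)$. On $S$, the indicator equals $\frac1{2\pi\mathrm i}\int_\gamma h_\zeta(w)\,dw$.

For $w\in\gamma$, apply Lemma 6 with all radii equal to $r=\varepsilon/256$ and with $c_j=w+jr\xi$. Here $\xi=\mathrm i$ on the diameter and $\xi=w/|w|$ on the arc. Every $c_j$ is at distance at least $\varepsilon$ from $S$. For $J=\lceil6/r\rceil$ we have $|c_J|\ge4$. Put
$$g(\zeta)=\frac1{2\pi\mathrm i}\int_\gamma\nu_J^w(h_\zeta)\,dw .$$
By (2.4) with $\rho=\varepsilon/2$, the function $g$ differs from the indicator on $S$ by at most $2^{2-N}/\varepsilon$. It is holomorphic in $|\zeta|<2$, where (2.3) bounds it by $2^{7N_J+1}$.

Let $\chi$ be its Taylor polynomial at $0$ of degree $8N_J$. By Cauchy's estimates, $\chi$ has size $17N_J$, and $|g-\chi|\le2^{1-N_J}$ on the closed unit disc. Take $N=\lceil CD/\varepsilon\rceil$. ∎

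**Lemma 9.** Let $0<\varepsilon\le1$ and $D\ge1$. Cut $\overline B(c,r)\subset\mathbb C^m$ into pieces by at most $q$ real hyperplanes that meet it. Assign to each piece a polynomial of size $D$ on $B(c,r)$. Then there is a polynomial $P$ of size $e^{C_q/\varepsilon}D$ on $B(c,r)$ that differs from the assigned polynomial by at most $e^{-D}$ at every point of the ball at distance at least $\varepsilon r$ from the hyperplanes.

*Proof.* Normalize to the unit ball. Write the hyperplanes as $\operatorname{Re}\ell_j=0$, where $\ell_j$ is a complex linear form of norm one plus a real constant of modulus at most one.

The pieces correspond to sign vectors $\kappa$. Let $P_\kappa$ be the assigned polynomial, or $0$ if the piece is empty. Take $\chi$ from Lemma 8 with parameters $\varepsilon/2$ and $C_qD$, and put
$$P=\sum_\kappa P_\kappa\prod_j\chi(\kappa_j\ell_j/2).$$
Sizes add under multiplication, which gives the size bound after enlarging the constant. At the stated points the error is at most $q\,4^q4^De^{-C_qD}\le e^{-D}$. ∎

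### The iteration

Fix a non-increasing summable sequence $\varepsilon_n\in(0,1]$. A *level-$n$ field of size $D$* is a field that agrees, on each $n$-cell with centre $c$, with a polynomial of size $D$ on $B(c,2^n)$. Such a field is bounded by $4^D$.

For $c'\in\Gamma_{n+1}$, at most $C$ points of $\Gamma_n$ lie within $3\cdot2^n$ of $c'$. Cut $\overline B(c',2^{n+1})$ by those bisecting hyperplanes of pairs of these points that meet it. Each piece lies in one $n$-cell.

Let $Z_n$ be the union, over $c'$, of the points of $\overline B(c',2^{n+1})$ within $\varepsilon_n2^{n+1}$ of these hyperplanes. This set contains the boundaries of all $n$-cells. By (4.1),
$$\mathbb P(\operatorname{dist}(0,Z_n)\le t)\le C(\varepsilon_n+t2^{-n})\qquad(0\le t\le2^n).\tag{5.1}$$

If $|c-c'|\le3\cdot2^n$, then size $2D$ on $B(c,2^n)$ implies size $4D$ on $B(c',2^{n+1})$. So Lemma 9 gives a constant $C_1=C_1(m)\ge1$ with the following property. Put
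$$D_1=1,\qquad D_{n+1}=e^{C_1/\varepsilon_n}D_n .$$
Every level-$n$ field $\tilde f_n$ of size $2D_n$ yields a level-$(n+1)$ field $f_{n+1}$ of size $D_{n+1}$ with
$$|f_{n+1}-\tilde f_n|\le e^{-D_n}\quad\text{outside }Z_n.\tag{5.2}$$
Note that $D_n^{1/n}\to\infty$.

We start with $f_1=0$. We take $\tilde f_n=f_n$, except at sparse levels $n_2<n_3<\cdots$, where we record information about $x$.

By Varadarajan's theorem [V], $X$ embeds equivariantly in a compact metric space with a continuous action. Smooth a dense sequence of continuous functions along the action, and rescale. This gives Borel functions $\phi_p:X\to[0,1]$, $p\ge1$, that separate points and are $1$-Lipschitz along orbits.

Put $l_k=n_k+k^2$. The *$k$-code* of $x$ is the array
$$\lfloor k\phi_p(T_wx)\rfloor,\qquad p\le k,\quad w\in k^{-1}\mathbb Z^d,\quad|w|\le2^{l_k+1}.$$
There are at most $\exp(C_k2^{dn_k})$ such arrays. Write $D=D_{n_k}$. If $n_k$ is large, we can label the arrays by distinct integers in $[5^D,2\cdot5^D]$. Let $b_k(x)$ be the label of the $k$-code of $x$.

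For each $c\in\Gamma_{l_k}(x)$, *mark* the $n_k$-cell containing $c$. On that cell, replace $f_{n_k}$ by
$$b_k(T_cx)+\sum_{j=1}^m(z_j-c_j)^2.\tag{5.3}$$
This defines $\tilde f_{n_k}$. Distinct marked cells are at least $12\cdot2^{n_k}$ apart.

Choose $n_k$ so large that, in addition:

* the polynomial (5.3) has size $2D$ on the ball of radius $2^{n_k}$ about the centre of its cell;
* its modulus exceeds $4^D+1$ on that cell;
* $\sum_{n\ge n_k}\varepsilon_n\le2^{-d(k+1)^2}$.

The first two requirements can be met because $4<5<e^2$ and $D_n/n\to\infty$. By (4.1), the union $Y_k$ of the marked cells satisfies
$$\mathbb P(\operatorname{dist}(0,Y_k)\le2^{n_k})\le C2^{-dk^2}.\tag{5.4}$$

### Convergence and growth

By (5.1), (5.4) and the Borel–Cantelli lemma, almost surely the ball $\overline B(0,2^{n/2})$ misses $Z_n$ for all large $n$, and also misses $Y_k$ when $n=n_k$. On this ball $f_n=\tilde f_n$ is a single polynomial. By (5.2), $f_n$ converges locally uniformly to an entire field $F$, and $M_F(2^{n/2})\le4^{D_n}+1$ for large $n$.

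For large $R$, take $n=\lfloor4\log R\rfloor$. Then $2^{n/2}\ge R$, so
$$\log\log M_F(R)\le1+\log D_n\le1+C_1n/\varepsilon_n .$$
Now choose
$$\varepsilon_n=\min\Big\{1,\ 8C_1\sup_{t\ge n/4}\frac t{\Phi(t)}\Big\}.$$
This sequence is summable, because
$$\sum_{k\ge0}2^k\sum_{l\ge k}\frac{2^l}{\Phi(2^l)}\le2\sum_{l\ge0}\frac{4^l}{\Phi(2^l)}<\infty .$$
For large $R$ we obtain $\log\log M_F(R)\le1+\frac12\Phi(n/4)\le\Phi(\log R)$.

### Injectivity

Let $U_k=\bigcup_{n\ge n_k}Z_n\cup\bigcup_{k'>k}Y_{k'}$. Outside $U_k$,
$$|F-\tilde f_{n_k}|\le\tau_k:=\sum_{n\ge n_k}e^{-D_n},$$
and $\tau_k\to0$. Also $\mathbb P(0\in U_k)\le C2^{-d(k+1)^2}$, so
$$\mathbb E\,|U_k\cap B(0,2^{l_k+1})|\le C2^{dn_k}2^{-2dk}.$$
Hence there is a Borel set $X_0$ of full measure on which $f_n\to F$ locally uniformly and this volume is $o(2^{dn_k})$.

Suppose that $x,y\in X_0$ and $F_x=F_y$. Let $k$ be large and put $n=n_k$. Choose $c\in\Gamma_{l_k}(x)$ with $|c|\le2^{l_k}$. Its marked cell contains a ball $B\subset B(c,2^{n+1})$ of radius $2^{n-1}$.

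On at least half of $B$, the functions $\tilde f_n$ belonging to $x$ and to $y$ differ by at most $2\tau_k<1$. At those points the function belonging to $y$ has modulus greater than $4^{D_n}$. So those points lie in marked cells of $y$. Since marked cells are far apart, they lie in a single one, which belongs to some $c'\in\Gamma_{l_k}(y)$.

The difference of the two polynomials (5.3) is affine. It is bounded by $2\tau_k$ on half of $B$, hence by $C\tau_k$ on $B(c,2^{n+1})$. Its linear part gives $|c-c'|\le C\tau_k$. Its value at $c$ then gives $|b_k(T_cx)-b_k(T_{c'}y)|<1$. So $T_cx$ and $T_{c'}y$ have the same $k$-code.

Read the code at a lattice point $w$ with $|w+c|\le\sqrt d/k$. This gives
$$|\phi_p(x)-\phi_p(y)|\le C(1/k+\tau_k)\qquad(p\le k).$$
Letting $k\to\infty$, we get $x=y$.

Finally, for almost every $x\in X_0$ there is $z\ne0$ with $T_zx\in X_0$. By freeness and injectivity, $F_x(\cdot+z)\ne F_x$. So $F$ is non-constant. ∎

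## 6. Moving singularities along a tree

Call a sequence $s_i\in(0,1]$, $i\ge0$, *admissible* if
$$\tfrac12\le s_{i+1}/s_i\le2,\qquad\sum s_i=\infty,\qquad\sum s_i^d<\infty .$$
Put $t_i=s_0+\dots+s_{i-1}$, with $t_0=0$.

**Proposition 10.** There is $C_2=C_2(d)\ge1$ with the following property. Given an admissible sequence, every free system carries a non-constant field of each class in Theorem 3 such that
$$v^*(e^{t_i/4})\le C_2i\quad\text{for large }i,\text{ almost surely},\tag{6.1}$$
$$\mathbb P(v(0)>C_2i)\le C\sum_{l\ge i}s_l^d\quad\text{for large }i.\tag{6.2}$$
For $\sigma$ as in Theorem 4(b), there is an entire field $F$, a function of $\sigma$, with divisor $\sigma$ and such that $\log^+\log^+\log^+|F|$ satisfies (6.1).

*Proof.* **The tree.** For $\lambda\in\mathbb R^d$, put $\gamma_\lambda(0)=\lambda$. Let $\gamma_\lambda(n)$ be the centre of the $n$-cell containing $\gamma_\lambda(n-1)$, and interpolate linearly. The speed on $[n-1,n]$ is at most $2^n$. Put
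$$c_i=c_i(\lambda)=\gamma_\lambda(t_i),\qquad r_i=s_i2^{t_i+2}.$$
Then (2.2) holds, and
$$|c_i-\lambda|\le2^{i+1},\qquad s_02^{-i}\le r_i\le2^{i+2}.\tag{6.3}$$

Let $\varrho_i=\inf_\lambda|c_i(\lambda)|$ and $B_i=B(0,\varrho_i/2)$. Call $i$ *safe* if $t_i\ge1$ and $\varrho_l\ge2^{11}r_l$ for all $l\ge i$.

If $n=\lfloor t_l\rfloor\ge1$, then $c_l(\lambda)$ depends on $\lambda$ only through $\gamma_\lambda(n)\in\Gamma_n$. So (4.1) gives, when $t_i\ge1$,
$$\mathbb P(i\text{ is not safe})\le C\sum_{l\ge i}s_l^d.\tag{6.4}$$
Similarly, the probability that some segment $\gamma_\lambda([n,n+1])$ comes within $2^{n/2}$ of $0$ is at most $C2^{-(d-1)n/2}$. Hence, almost surely,
$$\text{every large }i\text{ is safe and satisfies }B_i\supset B(0,2e^{t_i/4}).\tag{6.5}$$

**Subharmonic fields.** Let $\beta(z)=\alpha(25-|z|^2)_+^k$, where $k$ and then $\alpha$ are large in terms of $d$. For $|z|<5$,
$$\Delta\beta=\alpha(25-|z|^2)^{k-2}\big[4k(k-1)|z|^2-2kd(25-|z|^2)\big].$$
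So $\beta$ is $C^2$, with $\Delta\beta\ge0$ for $|z|\ge1$ and $\Delta\beta\ge1$ for $1\le|z|\le4$. Put $b=1+\|\Delta\beta\|_\infty$, and define
$$u^\lambda(z)=\sum_{i\ge0}b^ir_i^2\,\beta\Big(\frac{z-c_i(\lambda)}{r_i}\Big),\qquad u=\sum_{\lambda\in\Gamma_1}u^\lambda .$$
The $i$-th term is supported within $2^{i+5}$ of $\lambda$, and it vanishes on $B_i$ if $i$ is safe. So the double sum is locally finite. Moreover, for a suitable $C_2=C_2(d)$ and every safe $i$, we have $u\le e^{C_2i}$ on $\bigcap_{l\ge i}B_l$. With (6.4) and (6.5), this gives (6.1) and (6.2).

To check subharmonicity, fix $z$ and $\lambda$. If $z$ lies in no ball $B(c_i,r_i)$, then $\Delta u^\lambda(z)\ge0$. Otherwise, let $i$ be the last index for which it does. Then $1\le|z-c_{i+1}|/r_{i+1}\le4$, so
$$\Delta u^\lambda(z)\ge b^{i+1}-(b-1)\sum_{l\le i}b^l=1 .$$
Thus $u$ is subharmonic. It is non-constant because $\Delta u\ge1$ on $\Gamma_1$.

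**The Poisson equation.** Below, constants $C'$ may also depend on $s_0$. Let $G$ be the standard fundamental solution of $\Delta$. Put $G_z(w)=G(z-w)$ and $\omega(z)=(1+|z|)^{-d-1}$.

Apply Lemma 6, with a fixed $N=N(d)$, to each chain $c_i(\lambda)$. Put
$$g_i(z,\lambda)=G(z-\lambda)-\nu_i^\lambda(G_z).$$
Away from $z=c_i(\lambda)$, the Laplacian of $g_i$ in $z$ is the unit mass at $\lambda$. Also $g_0=0$. We claim that
$$|g_{i+1}-g_i|\le C'2^{-N_i}\omega(z-\lambda)\qquad\text{if }|z-c_{i+1}|\ge2^9r_i,\tag{6.6}$$
$$\big|g_i-G(z-\lambda)\mathbf 1_{\{|z-\lambda|<1\}}\big|\le C'2^{8N_i}\omega(z-\lambda)\qquad\text{if }|z-c_i|\ge2r_i.\tag{6.7}$$

For (6.6), apply (2.4) to $G_z-G_z(c_{i+1})$ with $\rho=|z-c_{i+1}|/2$. This gives the bound $Cr_i^{2-d}\theta^{2N_i}$, where $\theta=2^7r_i/|z-c_{i+1}|\le1/4$. By (6.3), $\theta(1+|z-\lambda|)\le2^{i+10}$. Hence
$$\theta^{2N_i}\le4^{-N_i}2^{(i+10)(d+1)}\omega(z-\lambda).$$
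Since $N_i=2^iN$, a factor $2^{-N_i}$ absorbs all factors exponential in $i$. This proves (6.6).

For (6.7), suppose first that $|z-\lambda|\ge2^{i+12}$. Then (6.6) applies to all earlier steps, and we sum it. Otherwise, (6.3) gives $|G_z|\le C'2^{di}$ on $B(c_i,r_i)$, and we use (2.3). In this case $1/\omega(z-\lambda)$ and $|G(z-\lambda)|\mathbf 1_{\{|z-\lambda|\ge1\}}$ are at most exponential in $i$. This proves (6.7).

Let $\sigma$ be an equivariant random positive measure of finite intensity. Then $S=\int\omega\,d\sigma$ is almost surely finite, and
$$\int\omega(z-\lambda)\,d\sigma(\lambda)\le S(1+|z|)^{d+1}.$$
If $i$ is safe, each point of $B_i$ is at distance at least $2^{10}r_i\ge2^9r_{i-1}$ from every $c_i(\lambda)$. Therefore:

* by (6.7), $u_i=\int g_i(\cdot,\lambda)\,d\sigma(\lambda)$ converges in $L^1(B_i)$ and solves $\Delta u_i=\sigma$ there;
* by (6.6), $e_i=\int(g_{i+1}-g_i)\,d\sigma$ is harmonic on $B_{i+1}$, where $|e_i(z)|\le C'2^{-N_i}S(1+|z|)^{d+1}$.

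By (6.5), $u=\lim u_i$ is a field with $\Delta u=\sigma$ on $\mathbb R^d$. For large $i$ and $|z|<2e^{t_i/4}$,
$$\Big|u(z)-\int_{|z-\lambda|<1}G(z-\lambda)\,d\sigma(\lambda)\Big|\le C'S\,2^{8N_i}(1+|z|)^{d+1}\le\exp(e^{i-1}).\tag{6.8}$$

**Harmonic and entire fields.** Take $\sigma$ to be Lebesgue measure, so that $\Delta u=1$ and $S$ is a constant. Interior estimates for the harmonic function $u-|z|^2/(2d)$, together with (6.8), bound the first and second derivatives of $u$ by $\exp(e^i)$ on $|z|\le e^{t_i/4}$, for large $i$.

If $i$ is safe, then $u=u_i+\sum_{l\ge i}e_l$ near $0$. Apply interior estimates to $u_i-|z|^2/(2d)$ on $B(0,s_02^{-i})$ and to $e_l$ on $B(0,s_02^{-l-1})$. They bound the same derivatives at $0$ by
$$C'4^i2^{8N_i}+C'\sum_{l\ge i}4^l2^{-N_l}.$$
This is at most $\exp(e^i)$ once $i$ exceeds a deterministic threshold.

For each $x$, the vectors $\xi$ for which $\partial_\xi u_x$ is constant form a proper subspace, because $\Delta u_x=1$. By Fubini's theorem, some unit vector $\xi$ makes $h=\partial_\xi u$ a non-constant harmonic field. By the bounds above and (6.4), it satisfies (6.1) and (6.2).

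If $d=2$, then $F=\partial h/\partial z$ is an entire field with the same bounds. It is non-constant, since by Theorem 2(a) the function $h$ is almost surely not affine.

**Prescribed zeros.** Let $d=2$, and let $\sigma$ be as in Theorem 4(b). Translations of $\sigma$ form a free system, and we work on that system. For $z\ne c_i(\lambda)$ put
$$W_i(z,\lambda)=(z-\lambda)\exp\big(-\nu_i^\lambda(\log(z-\cdot))\big).$$
This does not depend on the branch of the logarithm, because $\nu_i(1)=1$. It is holomorphic in $z$, with $W_0=1$ and $\log|W_i|=2\pi g_i$.

The proof of (6.6) applies unchanged to $\log(z-\cdot)$. Under the same condition it gives
$$W_{i+1}=W_i\exp\big(O(2^{-N_i}\omega(z-\lambda))\big).$$
In particular, $W_i=\exp(O(\omega(z-\lambda)))$ for $|z-\lambda|\ge2^{i+12}$. So, for safe $i$, the product $F_i=\prod_{\lambda\in\sigma}W_i(\cdot,\lambda)$ converges absolutely on $B_i$ and has divisor $\sigma$ there.

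On each compact set, $F_{i+1}=F_i\exp(O(2^{-N_i}))$ for large $i$. Hence $F=\lim F_i$ is an entire field with divisor $\sigma$, and $\log|F|=2\pi u$. Since $G<0$ on the unit disc, (6.8) gives the required bound. ∎

## 7. Choosing the sequence

Suppose that $a_i\in[0,1]$, $\sum a_i=\infty$ and $\sum a_i^d<\infty$. Put $s_i=\sup_l2^{-|i-l|}a_l$. Then $s_i\ge a_i$ and $s_i^d\le\sum_l2^{-d|i-l|}a_l^d$. So $(s_i)$ is admissible, and
$$\sum_{l\ge2i}s_l^d\le C\sum_{l\ge i}a_l^d+C2^{-i}.\tag{7.1}$$
In both proofs below we take $a_0=0$.

**Proof of Theorems 2(b) and 4(b).** Let $\Psi(y)$ be the length of $\{t>0:\Phi(t)\le y\}$. By Fubini's theorem,
$$\int_1^\infty\Big(\frac{\Psi(y)}y\Big)^ddy=\frac d{d-1}\int_0^\infty\Big(\frac t{\max(1,\Phi(t))}\Big)^{d-1}dt<\infty .$$
So $a_i=\min\{1,\,8\Psi(4C_2i)/i\}$ satisfies $\sum a_i^d<\infty$ and $\sum a_i=\infty$.

For large $R$, put $j=\lceil\Phi(\log R)/(4C_2)\rceil$. Then
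$$t_{2j}\ge\sum_{j\le i<2j}a_i\ge4\Psi(4C_2j)\ge4\log R .$$
By (6.1), $v^*(R)\le2C_2j\le\Phi(\log R)$. The same argument applies to $\log^+\log^+\log^+|F|$ in the case of prescribed zeros. ∎

**Proof of Theorem 3(b).** Choose $k_0$ with $2^{k_0}\ge4C_2$. For $k\ge0$ put
$$\psi_k=\min\{\psi(2^{k+k_0}),\,2^{-k(d-1)}\},\qquad q_k=\psi_k-\psi_{k+1}\ge0.$$
The hypothesis gives $\sum_k2^{k(d-1)/d}\psi_k^{1/d}=\infty$. Since $\psi_k^{1/d}\le\sum_{l\ge k}q_l^{1/d}$, we also have $\sum_k2^{k(d-1)/d}q_k^{1/d}=\infty$.

For small $\varepsilon>0$, set $a_i=\varepsilon(2^{-k}q_k)^{1/d}$ for $2^k\le i<2^{k+1}$. Then $\sum a_i=\infty$ and $\sum_{i\ge2^k}a_i^d=\varepsilon^d\psi_k$.

Let $k$ be large and $C_22^{k+1}\le t\le C_22^{k+2}$. By (6.2) and (7.1),
$$\mathbb P(v(0)>t)\le C\varepsilon^d\psi(t)+C2^{-2^k}.$$
Choose $\varepsilon$ with $C\varepsilon^d\le1/2$. Since $\psi(t)\ge t^{-A}$, the right side is at most $\psi(t)$ for large $t$. ∎
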